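\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\EE{\mathcal E}
\def\NN{\mathcal N}
\def\HH{\mathcal H}
\def\s{\sigma}
\def\z{\zeta}
\def\e{\varepsilon}
\def\L{\Lambda}
\def\O{\Omega}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title{Superpolynomial relaxation of Glauber dynamics\\ in Pirogov--Sinai phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Glauber dynamics for finite-range lattice models with finitely many ground states, each of which minimizes all local energies. We prove that at low temperature, in every stable phase and every dimension $d\ge2$, equilibrium time correlations decay faster than any power. No symmetry, monotonicity or correlation inequality is assumed.

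The main step shows that a droplet made of any number of phases can be removed by dilation, across a free energy barrier that is negligible compared with its cost. As an application we treat the hard-core gas at high fugacity on a torus with $N$ sites. Started from a random ground state, its Glauber dynamics reaches equilibrium in $N^{1+o(1)}$ updates. This solves the hard-core case of a problem of Helmuth, Perkins and Regts.
\end{abstract}

\section{Introduction}

Pirogov--Sinai theory describes the equilibrium states of a large class of lattice models at low temperature. It constructs their pure phases and shows that spatial correlations in each of them decay exponentially \cite{Z,BI,FV}. Much less is known about correlations in time. When phases coexist, a droplet of one phase inside another has no bulk free energy that would make it shrink. Large droplets are rare but long-lived, and they govern the relaxation. On this basis Huse and Fisher \cite{HF} predicted stretched exponential decay for the Ising model in $d=2$ and exponential decay in higher dimensions.

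For the planar Ising model, superpolynomial decay is proved in \cite{LMST}, and Ganguly and Gheissari \cite{GG} recently obtained a stretched exponential bound. Exponential decay is false there \cite{BM}. In $d\ge3$ the bounds that we know of are slower than every power of $t$, even for the Ising model. Gheissari and Sinclair \cite{GS} proved the rate $\exp(-c(\log t)^{1/(d-1)})$ at all subcritical temperatures; see also the finite-volume gap estimate of \cite{Sug}. These proofs use monotonicity, and \cite{GS} names its absence as a major obstacle already for the Potts model. The recent gap criterion of Yin and Khemani \cite{YK} does not need monotonicity, but its mixing hypothesis excludes phase coexistence.

There is a related algorithmic question. Helmuth, Perkins and Regts \cite[Section 7]{HPR} proposed to sample on the torus by running Glauber dynamics from a uniformly chosen ground state. They posed the problem of proving this efficient for the low-temperature Potts model or the high-fugacity hard-core model. For the Ising model, \cite{GS} gives $N^{1+o(1)}$ updates in $d=2$ and a quasi-polynomial number in $d\ge3$. On random regular graphs, Galanis and \v Stefankovi\v c \cite{GaSt} obtained $N^{3/2+o(1)}$ for several models, including the bipartite hard-core model.

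In this paper we prove superpolynomial decay in all stable phases of general finite-range models (Theorem \ref{decay}). It follows from a weak Poincar\'e inequality with constants independent of the volume (Theorem \ref{wpi}). We also solve the problem of \cite{HPR} for the hard-core model in all dimensions (Theorem \ref{hc}).

Let us explain the difficulty. A droplet of size $R$ has probability $e^{-cR^{d-1}}$. Sweeping a hyperplane across it removes it in time $e^{CR^{d-1}}$. For superpolynomial decay the second exponent must be $o(R^{d-1})$. We obtain this in two steps. First we observe the system through majority spins on large blocks. Two samples with nearly the same block spins disagree only on small clusters, so the dynamics passes easily from one to the other. Then we show that shrinking the block picture by a dilation decreases its probability by at most a factor $e^{o(R^{d-1})}$. For this we cut nearly flat pieces out of the interfaces and paste them into the shrunken picture. Surface tensions never have to be constructed.

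Several tools are borrowed. Exchanging disagreement clusters of two samples goes back to van den Berg \cite{vdB}. Its combination with canonical paths to prove weak Poincar\'e inequalities appears in \cite{GaSt}; we use versions of it in Lemma \ref{paths} and in \eqref{ES}, with the encoding of \cite{JS} and cut-width bounds as in \cite{BKMP}. Covering an interface by balls in which it is nearly flat is familiar from the Wulff construction \cite{Bod,CP}. For the hard-core model we release frozen spins one at a time, as in \cite{GG}.

Section 2 states the results. Section 3 contains the equilibrium estimates. Theorems \ref{wpi} and \ref{decay} are proved in Section 4, and Theorem \ref{hc} in Section 5.

\section{Main Results}

\subsection{A weak Poincar\'e inequality for stable phases}\label{model}

Let $d\ge2$, let $S$ be a finite set, and let $\theta_x$ denote the shifts on $S^{\Z^d}$. Fix a local function $u_0\ge0$. A \emph{ground state} is a configuration $\s$ with $u_0(\theta_x\s)=0$ for all $x$. We assume that the set of ground states is finite and non-empty. This is the usual sufficient condition for the Peierls condition \cite{HS}. Consider the Hamiltonian
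\begin{equation}\label{ham}
H(\s)=\sum_{x\in\Z^d}(\beta u_0+u_1)(\theta_x\s),\qquad \beta\ge\beta_0,\quad \|u_1\|_\infty\le c_0\beta ,
\end{equation}
where $u_1$ is any function of the spins in a fixed finite set. The constant $\beta_0$ is large and $c_0>0$ is small, depending only on $u_0$ and on this set. Examples are the Ising, Potts and Blume--Capel models and all their small shift-invariant finite-range perturbations.

Pirogov--Sinai theory singles out a non-empty set of \emph{stable} ground states $q$ and constructs a pure phase $\mu^q$ for each of them. The definition is recalled in Section \ref{contours}. Let $E_x$ be the conditional expectation given all spins other than $\s_x$. The Glauber dynamics has generator $\sum_x(E_x-1)$, semigroup $P_t$ and Dirichlet form
\[
\EE(F)=\sum_x\mu^q\bigl((F-E_xF)^2\bigr).
\]
We write $\delta_x(F)$ for the largest change of $F$ caused by changing $\s_x$.

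\begin{thm}\label{wpi}
Let $q$ be a stable ground state of \eqref{ham}. For every $\e>0$ there is $C_\e<\infty$ such that, for all local functions $F$ and all $\delta\in(0,1]$,
\begin{equation}\label{eq:wpi}
\Var_{\mu^q}(F)\le C_\e\,\delta^{-\e}\,\EE(F)+\delta\sum_x\delta_x(F)^2 .
\end{equation}
\end{thm}

The constant may depend on $H$, but not on the support of $F$. Other ground states may be stable or unstable.

\subsection{Decay of time correlations}

\begin{thm}\label{decay}
Let $q$ be a stable ground state of \eqref{ham}. For every local function $F$ and every $k$ there is $C<\infty$ such that
\[
\Var_{\mu^q}(P_tF)\le Ct^{-k}\qquad\text{for all }t\ge1 .
\]
\end{thm}

By reversibility, the left side is the equilibrium autocovariance of $F$ at time $2t$. The proof uses a compactness argument and gives no explicit rate beyond this.

\subsection{Sampling the hard-core gas from a ground state}

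The hard-core model with fugacity $z$ gives weight $z^{\sum_x\s_x}$ to each $\{0,1\}$-valued configuration in which no two nearest neighbours are occupied. Its ground states on $\Z^d$ are the two checkerboards. For a checkerboard $\omega$, let $\pi^\omega$ be the Gibbs measure obtained with boundary condition $\omega$. For even $n$, let $\pi_n$ be the hard-core measure on $(\Z/n\Z)^d$, and put $N=n^d$. An \emph{update} resamples the spin at a uniformly chosen site.

\begin{thm}\label{hc}
For each $d\ge2$ there is $z_0$ such that the following holds for all $z\ge z_0$, $\e>0$ and $k\ge1$.
\begin{enumerate}
\item On $\Z^d$ we have $|P_tF(\omega)-\pi^\omega(F)|=O(t^{-k})$ for every local $F$ and both checkerboards $\omega$.
\item Let $n$ be even and large enough. Start from a uniformly chosen checkerboard on the torus and perform at least $N^{1+\e}$ updates. The resulting law is within total variation distance $N^{-k}$ of $\pi_n$.
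\end{enumerate}
\end{thm}

The passage from equilibrium to a deterministic start uses the monotonicity of this model. We do not claim it for general $H$.

\section{On the equilibrium estimates}

Distances on $\Z^d$ are $\ell^\infty$-distances. Two sites are \emph{adjacent} if their distance is $1$, and connectedness refers to this relation. A \emph{bond} is a pair of sites at Euclidean distance $1$. We write $\diam X$ for the number of sites along a side of the smallest cube containing $X$. Balls $B(x,r)$ and spheres are Euclidean.

\subsection{Contours}\label{contours}

The ground states form a finite shift-invariant set, so they are periodic. Grouping sites into blocks changes $\EE(F)$ and $\sum_x\delta_x(F)^2$ by bounded factors. We may therefore assume that the ground states are the constant configurations with values in a set $Q\subset S$.

Put $K_x=x+[-\rho,\rho]^d$. A site $x$ is \emph{$m$-correct}, for $m\in Q$, if $\s\equiv m$ on $K_x$. The set of all other sites, the \emph{incorrect} ones, is $I(\s)$. For a suitable $\rho\ge1$ we can write $H=\sum_xU_x$, where $U_x=U\circ\theta_x$ depends on the spins in $K_x$ and
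\begin{equation}\label{normal}
U_x=e_m\ \text{ if $x$ is $m$-correct},\qquad U_x\ge\max_me_m+\tau\ \text{ if }x\in I(\s).
\end{equation}
Here $\tau$ is as large as we wish when $\beta_0$ is large. To see this, let $\psi_b=0$ if both ends of the bond $b$ carry the same value from $Q$, and $\psi_b=1$ otherwise. By compactness, the average $\bar u_0$ of the shifts of $u_0$ over a large cube satisfies $\bar u_0\ge c\sum_{b\ni0}\psi_b$ with $c>0$. Take
\[
U=\beta\Bigl(\bar u_0-c\sum_{b\ni0}\psi_b\Bigr)+\beta c'\sum_{b\subset K_0}\psi_b+u_1,
\]
with $c'>0$ chosen so that the terms $\psi_b$ cancel in $H$. Then \eqref{normal} holds with $\tau=(c'-2c_0)\beta$.

We use the standard contour formalism \cite[Chapter 7]{FV}. A \emph{contour} $\gamma$ is a finite component of $I(\s)$ together with the spins on it, and $|\gamma|$ is its number of sites. Its \emph{hull} $\hat\gamma$ is obtained by filling its holes, so $|\hat\gamma|\le|\gamma|\diam\gamma$. The sites adjacent to $\hat\gamma$ are all $m$-correct for a single $m$, and $\gamma$ is then an \emph{$m$-contour}. It \emph{fits in} a set $Y$ if $Y$ contains $\hat\gamma$ and all sites adjacent to it. A contour is \emph{external} if it does not lie in the hull of another one.

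A \emph{domain} is a finite set $V$ with connected complement. Put $V^\circ=\{x:\dist(x,V^c)>\rho+1\}$. Let $\O^m(V)$ be the set of configurations equal to $m$ off $V^\circ$. Let $\mu^m_V$ be the probability measure on it with weights $\exp(-\sum_{x\in V}U_x)$.

The polymer representation provides shift-invariant weights $w(\gamma)>0$ with the following property. The total weight of the $\s\in\O^m(V)$ with prescribed external contours is $e^{-e_m|V|}\sum\prod w(\gamma)$. The sum runs over all families of $m$-contours, at mutual distance greater than $1$, with these external members. We call such an ensemble a \emph{gas}. In a gas, the conditional probability of $\gamma$ given the other contours is at most $w(\gamma)$. Hence the gas is dominated by the family in which each $\gamma$ is present independently with probability $\min(w(\gamma),1)$.

We use three published facts, valid for large $\tau$. The first two are due to Zahradn\'\i k \cite{Z} and Borgs and Imbrie \cite{BI}. The third is the cluster expansion \cite{KP}.

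\begin{itemize}
\item[(P1)] There are $f\in\R$, numbers $a_m\ge0$ with $\min_ma_m=0$, and shift-invariant classes $\mathcal C_m$ of $m$-contours with the following properties. We have $w(\gamma)\le e^{-\tau|\gamma|/2}$ on $\mathcal C_m$. The class $\mathcal C_m$ contains all $m$-contours with $a_m\diam\gamma\le1$. The gas restricted to $\mathcal C_m$ has pressure $e_m-f-a_m$. One calls $m$ \emph{stable} if $a_m=0$.
\item[(P2)] For stable $q$ there is a shift-invariant Gibbs measure $\mu^q$ such that $|\mu^q_V(F)-\mu^q(F)|\le C_Fe^{-c\dist(0,V^c)}$ for local $F$.
\item[(P3)] Consider a shift-invariant subclass of $\mathcal C_m$. The gas of its contours that fit in a finite set $Y$ has partition function $\exp\sum_{X\subset Y}\varphi(X)$. Here $\varphi$ is shift-invariant, vanishes unless $X$ is connected, and satisfies $\sum_{X\ni0}|\varphi(X)|e^{\diam X}\le1/|S|$.
\end{itemize}

From now on $q$ is stable and $\mu_V=\mu_V^q$. The parameter $R$ is a large integer, and
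\[
A=R^{d-1}.
\]
Unless stated otherwise, $V$ is a domain with $\diam V\le R^{4d}$. Constants may depend on $H$. Estimates hold for large $R$, and all error terms $o(\cdot)$ are uniform in $V$.

\subsection{Skeletons}

\begin{defn}
An $m$-contour is \emph{small} if $m$ is stable and $\diam\gamma\le R^{1/4}$, or if $m$ is unstable and $a_m\diam\gamma\le1$. The \emph{skeleton} $\xi(\s)$ is obtained from $\s$ by filling the hull of each outermost small contour with its exterior value.
\end{defn}

No contour of a skeleton is small. For large $R$, all small contours have diameter at most $R^{1/4}$.

Let $\z\in\O^q(V)$ be arbitrary. Let $C_m(\z)$ be its set of $m$-correct sites, and put $V_m=V\cap C_m(\z)$. A \emph{decoration} of $\z$ is obtained by inserting, for each $m$, mutually external small $m$-contours that fit in $V_m$, with arbitrary interiors. Let $W(\z)$ be the total weight of all decorations. If $\z$ is a skeleton, its decorations are exactly the $\s$ with $\xi(\s)=\z$.

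Let $\varphi_m$ be given by (P3) for the class of small $m$-contours. An $m$-contour inside the hull of a small $m$-contour is small. Therefore
\begin{equation}\label{W}
\log W(\z)=-\sum_{x\in V}U_x(\z)+\sum_m\sum_{X\subset V_m}\varphi_m(X).
\end{equation}
Put $b_m=e_m-f-\sum_{X\ni0}\varphi_m(X)/|X|$. The last sum is the pressure of the small $m$-contours. Adding a contour $\gamma$ to a gas multiplies its partition function by a number between $1$ and $1+w(\gamma)$. Hence $b_m\ge a_m$ for all $m$, and $b_m\le e^{-R^{1/4}}$ for stable $m$.

The set $D(\z)$ of \emph{defects} consists of $I(\z)$ and the sets $C_m(\z)$ with $m$ unstable. We define an effective energy $h_x(\z)$. It is $0$ off $D(\z)$, it is $b_m$ on $C_m(\z)$ for unstable $m$, and on $I=I(\z)$ it is
\[
h_x(\z)=U_x(\z)-f+\sum_m\sum_{X\ni x}\varphi_m(X)\frac{|X\cap C_m(\z)|}{|X|\,|X\cap I|}.
\]

\begin{lem}\label{eff}
The function $h_x$ is shift-covariant and $0\le h_x\le C$. It is at least $\tau-1$ on $I$ and at least $a_m$ on $C_m$. If $\z=\z'$ within distance $\ell+\rho$ of $x$, then $|h_x(\z)-h_x(\z')|\le2e^{-\ell}$. Moreover,
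\begin{equation}\label{eq:eff}
\Bigl|\log\frac{W(\z)}{W(q)}+\sum_xh_x(\z)\Bigr|\le1+|I|\,e^{-\dist(I,V^c)} .
\end{equation}
\end{lem}

\begin{proof}
The first claims follow from \eqref{normal}, (P3) and $f\le e_q$. By \eqref{W},
\[
\log W(\z)+f|V|=-\sum_{x\in I}(U_x-f)-\sum_mb_m|V_m|-\sum_m\sum_{X\not\subset V_m}\varphi_m(X)\frac{|X\cap V_m|}{|X|}.
\]
Subtract the same identity for the constant configuration $q$. The terms $b_m$ with $m$ stable contribute at most $1$ in absolute value. A connected set $X$ disjoint from $I$ lies in a single $C_m(\z)$, and its terms cancel. A set $X$ meeting $I$ gives its share of $-\sum_xh_x$, plus $\varphi_q(X)$ if $X\not\subset V$. These extra terms are bounded by (P3).
\end{proof}

The next lemma allows us to discard part of a skeleton. Let $\partial Y$ be the set of sites outside $Y$ that are adjacent to $Y$.

\begin{lem}\label{fill}
Let $Y$ be a finite set. Let $\mathcal F$ be a family of skeletons in $\O^q(V)$ that agree on $Y$ and have the same set $J=I(\xi)\cap\partial Y$. Then
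\[
\sum_{\xi\in\mathcal F}\exp\Bigl(-\frac12\sum_{x\notin Y}h_x(\xi)\Bigr)\le2^{|J|+1}.
\]
\end{lem}

\begin{proof}
Give weight $e^{-(\tau-1)/2}$ to each incorrect site outside $Y$, and weight $e^{-a_m/2}$ to each $m$-correct one. First choose the components of $I(\xi)\setminus Y$ that meet $J$, with their spins. The total weight of these choices is at most $2^{|J|}$. Every other component is a whole contour of $\xi$, so it is not small.

Now scan $V\setminus Y$ in lexicographic order, skipping the sites of components already chosen. When $x$ is reached, the spins at all earlier sites are known. Let $m$ be the spin at $x-(1,0,\dots,0)$. Either $x$ is $m$-correct, or it is the first site of a new $m$-contour, which we then choose. For stable $m$, these alternatives have total weight at most $1+e^{-R^{1/4}}$. For unstable $m$, the total is at most
\[
e^{-a_m/2}+\sum_{j>1/a_m}10^{-j}\le e^{-a_m/2}+\tfrac15\min(a_m,1)\le1 .
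\]
The product over $x\in V$ is at most $2$.
\end{proof}

The probability of a skeleton $\xi$ is at most $W(\xi)/W(q)$. Also $\frac12\sum_xh_x-|I|\ge c|D|$ for some $c>0$. So \eqref{eq:eff} and Lemma \ref{fill} with $Y=\emptyset$ give
\begin{equation}\label{tail}
\mu_V\bigl(|D(\xi(\s))|\ge j\bigr)\le2e\cdot e^{-cj}.
\end{equation}

\subsection{Pictures}

Put $s=\lfloor R^{1-1/(2d)}\rfloor$ and divide $\Z^d$ into cubes of side $s$, called \emph{cells}. The \emph{disagreement clusters} of two configurations are the components of the set where they differ, with sites joined when their distance is at most $2\rho$.

\begin{lem}\label{dust}
Let $\z,\z'\in\O^q(V)$. Let $\s,\s'$ be independent decorations of them, chosen with probabilities proportional to their weights. With probability at least $1-\exp(-R^{d-4/5})$,
\begin{enumerate}
\item $\s=\z$ on at least $9/10$ of every cell, and
\item every disagreement cluster of $\s,\s'$ has at most $2(|\{\z\ne\z'\}|+s^d)$ sites.
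\end{enumerate}
\end{lem}

\begin{proof}
The inserted contours are the external contours of gases. So they are dominated by two independent families of independently present small contours. Let $\nu(X)$ be the total volume of the hulls in these families that come within distance $2\rho$ of $X$. Put $\vartheta=R^{-1/4}$, so that $\vartheta|\hat\gamma|\le|\gamma|$. For large $\tau$,
\[
\log\E e^{2\vartheta\nu(X)}\le4\vartheta\sum_{\gamma:\,\dist(\hat\gamma,X)\le2\rho}w(\gamma)|\hat\gamma|e^{2|\gamma|}\le\vartheta|X|/10 .
\]
Thus the first claim fails in a given cell with probability at most $e^{-\vartheta s^d/10}$.

For the second claim, fix $x\in V$ and put $j=|\{\z\ne\z'\}|+s^d$. Start from the set $\{\z\ne\z'\}\cup\{x\}$. Examine its sites one at a time, and add to it all new hulls within distance $2\rho$ of the examined site. The final set contains the cluster of $x$. If it has more than $2j$ sites, the first $2j$ examinations have added more than $j$ sites. This has probability at most $e^{\vartheta j/5-2\vartheta j}\le e^{-\vartheta s^d}$. Since $\vartheta s^d\sim R^{d-3/4}$, a union bound finishes the proof.
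\end{proof}

The \emph{picture} $p(\s)$ assigns to all sites of a cell the most frequent spin in that cell, with ties broken by a fixed order. A cell is \emph{pure} if one value occupies more than $3/4$ of it.

We identify a function on $\Z^d$ with a function on $\R^d$ that is constant on the cubes $(x+[0,1)^d)/R$. For $u,v:\R^d\to S$, let $\|u-v\|$ be the Lebesgue measure of $\{u\ne v\}$. Put
\[
\NN(u,r)=\{\s\in\O^q(V):\|p(\s)-u\|\le r\}.
\]
Call $\s$ \emph{regular} if $|D(\xi(\s))|\le MA$ and $\s=\xi(\s)$ on at least $9/10$ of every cell. By \eqref{tail} and Lemma \ref{dust}, we can fix $M$ so that
\begin{equation}\label{reg}
\mu_V(\s\text{ is not regular})\le e^{-4A}.
\end{equation}

\begin{lem}\label{pic}
\begin{enumerate}
\item Let $\z\in\O^q(V)$ have $|I(\z)|=O(A)$, and let $\s=\z$ on at least $9/10$ of every cell. Then $\|p(\s)-\z\|=o(1)$, and the impure cells of $\s$ contain $o(R^d)$ sites.
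\item The picture of a regular configuration differs from $q$ on $O(R^d)$ sites, hence on $O(R^{1/2})$ cells. There are $e^{o(A)}$ such pictures.
\item For fixed $r>0$ we have $\mu_V(\NN(q,r))=1-o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a bond \emph{broken} if $\z$ differs at its two ends. Both ends are then incorrect, so there are $O(A)$ broken bonds. By the discrete Poincar\'e inequality, the number of sites of a cell where $\z$ is not its most frequent value is at most $Cs$ times the number of broken bonds in the cell. The total over all cells is $O(sA)=o(R^d)$. So, apart from cells of total volume $o(R^d)$, one value of $\z$ occupies $9/10$ of each cell. The same value occupies $8/10$ of that cell in $\s$. This proves 1.

The isoperimetric inequality gives $|\{\z\ne q\}|\le C|I(\z)|^{d/(d-1)}$. With 1, this gives the first claim of 2. The number of pictures is then at most $\exp(CR^{1/2}\log R)$. The same inequality and \eqref{tail} with $j=\sqrt A$ give 3.
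\end{proof}

\section{On the proofs of Theorems \ref{wpi} and \ref{decay} and related results}

The main ingredient is a finite-volume inequality. Let $\EE_V$ be the Dirichlet form of $\mu_V$, and put $\osc F=\max F-\min F$.

\begin{prop}\label{local}
Let $V$ be a domain with $\diam V\le R^{3d}$, and assume one of the following.
\begin{itemize}
\item[(i)] $V$ contains the $R^2$-neighbourhood of a cube $\L$ centred at $0$, and $\O'$ is the set of $\s\in\O^q(V)$ whose skeleton equals $q$ off $\L$.
\item[(ii)] $S=Q=\{0,1\}$, $H(\s\vee\s')+H(\s\wedge\s')\le H(\s)+H(\s')$, and $\O'=\O^q(V)$.
\end{itemize}
Let $\e>0$, and let $R$ be large, depending only on $\e$ and $H$. Then for every function $F$ on $\O^q(V)$ there is a number $c_F$ with
\[
\mu_V\bigl((F-c_F)^2\,1_{\O'}\bigr)\le e^{\e A}\EE_V(F)+e^{-A}(\osc F)^2 .
\]
\end{prop}

Case (i) keeps large droplets away from the boundary, which could otherwise attract them. Case (ii) is used only for the hard-core model.

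\subsection{Comparison of nearby pictures}

A \emph{hybrid} of $\s$ and $\s'$ is a configuration that agrees at each site with one of them.

\begin{lem}\label{paths}
Let $\mathcal G$ be a set of pairs in $\O^q(V)$ whose disagreement clusters have at most $v$ sites. Let $\HH$ contain all hybrids of these pairs. Then
\[
\sum_{(\s,\s')\in\mathcal G}\mu_V(\s)\mu_V(\s')\bigl(F(\s)-F(\s')\bigr)^2\le C|V|\,e^{Cv^{1-1/d}}\mu_V(\HH)\,\EE_V(F).
\]
\end{lem}

\begin{proof}
Call two sites \emph{close} if their distance is at most $2\rho$. We first show that any set of $j$ sites can be ordered so that each initial segment separates at most $Cj^{1-1/d}$ close pairs. In each coordinate direction, move two hyperplanes inwards as long as at most $j/(4d)$ of the sites lie strictly beyond each. The resulting box contains at least $j/2$ sites, so one of its sides is at least $(j/2)^{1/d}$. Every cut across that side leaves at least $j/(4d)$ sites in each part. By averaging, for large $j$ one such cut separates at most $Cj^{1-1/d}$ close pairs. Order the two parts recursively, one after the other. The costs form a geometric series.

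Given $(\s,\s')\in\mathcal G$, order the disagreement set cluster by cluster in this way, by a rule that depends on this set only. Change $\s$ into $\s'$ in this order. Let $\chi$ be an intermediate configuration and $\tilde\chi$ the complementary hybrid. We have $U_x(\chi)+U_x(\tilde\chi)=U_x(\s)+U_x(\s')$ unless $K_x$ meets both the changed and the unchanged part of the disagreement set. Hence
\[
\mu_V(\s)\mu_V(\s')\le e^{Cv^{1-1/d}}\mu_V(\chi)\mu_V(\tilde\chi).
\]
The pair $(\chi,\tilde\chi)$ and the next site to be changed determine $(\s,\s')$. Apply the Cauchy--Schwarz inequality along the path, which has at most $|V|$ steps, and sum over $\tilde\chi\in\HH$. The claim follows because single-site conditional probabilities are bounded below.
\end{proof}

For events $E,E'$, let $\Delta(E,E')$ be the $L^2$-norm of $F(\s)-F(\s')$, where $\s\sim\mu_V(\cdot|E)$ and $\s'\sim\mu_V(\cdot|E')$ are independent. This quantity satisfies the triangle inequality.

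\begin{lem}\label{link}
For every $\e>0$ there is $r>0$ such that the following holds for large $R$. Let $E,E'$ be sets of regular configurations in a common set $\NN(u,r)$, both of probability at least $\alpha\ge e^{-3A}$. Then
\[
\Delta(E,E')^2\le\alpha^{-1}e^{\e A}\EE_V(F)+e^{-4A}(\osc F)^2 .
\]
\end{lem}

\begin{proof}
Put $j_0=\lceil12/\e\rceil$ and $r_j=4^jr$. Since $\mu_V(\NN(u,r_0))\ge e^{-3A}$, there is $j<j_0$ with
\[
\mu_V(\NN(u,r_{j+1}))\le e^{\e A/4}\mu_V(\NN(u,r_j)).
\]
Let $E^*$ be the set of regular configurations in $\NN(u,r_j)$. By \eqref{reg}, it has at least half the probability of $\NN(u,r_j)$.

Take $(\s,\s')\in E\times E^*$. If a cell is pure with the same value in both, that value is the majority in every hybrid. By Lemma \ref{pic}, all hybrids therefore lie in $\NN(u,2r_j+o(1))\subset\NN(u,r_{j+1})$. Also, the two skeletons differ on at most $(2r_j+o(1))R^d$ sites. Apply Lemma \ref{dust} conditionally on the skeletons. Apart from a set of pairs of $\mu_V\otimes\mu_V$-measure at most $\exp(-R^{d-4/5})$, all disagreement clusters have at most $2r_{j_0}R^d$ sites. Lemma \ref{paths} now gives
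\[
\Delta(E,E^*)^2\le\frac{C|V|}{\alpha}\exp\Bigl(Cr_{j_0}^{1-1/d}A+\frac{\e A}4\Bigr)\EE_V(F)+2e^{6A-R^{d-4/5}}(\osc F)^2 .
\]
The same bound holds for $E'$. Choose $r$ so that $Cr_{j_0}^{1-1/d}\le\e/4$, and use the triangle inequality.
\end{proof}

In the setting of Proposition \ref{local}, let $E_p$ be the set of regular configurations in $\O'$ with picture $p$. The next lemma says that there is no barrier of order $A$ between $p$ and the constant picture.

\begin{lem}\label{barrier}
Let $\e,r>0$ and let $R$ be large. Suppose that $\mu_V(E_p)\ge e^{-2A}$. Then there are functions $p=p_0,p_1,\dots,p_l=q$ on $\R^d$, with $l\le R^C$, such that for all $j$
\[
\|p_j-p_{j+1}\|\le r,\qquad\mu_V(\NN(p_j,r))\ge e^{-\e A}\mu_V(E_p).
\]
\end{lem}

We prove case (i) in Section \ref{dilation} and case (ii) in Section \ref{hardcore}.

\begin{proof}[Proof of Proposition \ref{local}]
Let $\e<1/2$, and let $2r$ be the radius given by Lemma \ref{link}. Let $E^q$ be the set of regular configurations in $\NN(q,r)$, and put $c_F=\mu_V(F|E^q)$.

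Suppose that $\mu_V(E_p)\ge e^{-2A}$. Join $E_p$ to $E^q$ through the regular parts of the sets $\NN(p_j,r)$. Lemma \ref{link} applies to consecutive sets with $\alpha=\frac12e^{-\e A}\mu_V(E_p)$. By Jensen's inequality and the triangle inequality,
\[
\mu_V\bigl((F-c_F)^21_{E_p}\bigr)\le\mu_V(E_p)\Delta(E_p,E^q)^2\le(l+1)^2\bigl(2e^{2\e A}\EE_V(F)+e^{-4A}(\osc F)^2\bigr).
\]
Every other picture contributes at most $e^{-2A}(\osc F)^2$, and so do the irregular configurations. There are $e^{o(A)}$ pictures. This proves the claim with $3\e$ in place of $\e$.
\end{proof}

\subsection{Shrinking droplets by dilation}\label{dilation}

For $u:\R^d\to S$, let $\Per(u;\cdot)$ be the sum of the perimeter measures of the sets $\{u=m\}$, and let $\Per(u)$ be its total mass. A function is \emph{flat at $x$} if it is constant on each side of a hyperplane through $x$.

We use the structure theorem for partitions of finite perimeter \cite[Theorems 3.59 and 4.17]{AFP}. At $\Per(u;\cdot)$-almost every $x$, the functions $u(x+t\,\cdot)$ converge locally in measure to a function flat at $0$ as $t\to0$. At such points $t^{1-d}\Per(u;B(x,t))$ converges to a positive constant depending only on $d$.

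\begin{lem}\label{flat}
Let $u_n:\R^d\to S$ satisfy $\Per(u_n)\le C_1$. Assume that each set $\{u_n\ne q\}$ is bounded, and that the set where $u_n$ is not a stable value has measure tending to $0$. Let $\eta\in(0,1/8)$. Along a subsequence there are functions $v_n$ with stable values, and disjoint closed balls $B(x_{i,n},r_i)$, $1\le i\le k$, with $k$ and $r_i\le1$ independent of $n$, such that:
\begin{itemize}
\item[(a)] $\|u_n-v_n\|\le C\eta$, $\Per(v_n)\le C$ and $\sum_ir_i^{d-1}\le C$;
\item[(b)] the balls and the set $\{v_n\ne q\}$ lie within distance $C/\eta$ of $\{u_n\ne q\}$;
\item[(c)] in the $i$-th ball, $u_n$ and $v_n$ each differ from one and the same function flat at $x_{i,n}$ on a set of measure at most $\eta^2r_i^d$;
\item[(d)] the perimeter of $v_n$ outside $\bigcup_iB(x_{i,n},(1-2\eta)r_i)$ is at most $C\eta$.
\end{itemize}
The constant $C$ depends only on $C_1$, $d$ and $|S|$.
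\end{lem}

\begin{proof}
By the isoperimetric inequality, $\{u_n\ne q\}$ has volume at most $C$. By averaging, choose a grid of cubes of side $1/\eta$ such that volume at most $C\eta$ of this set lies within distance $1$ of the faces. Call a cube \emph{light} if it contains volume at most $\eta^d$ of the set. By the relative isoperimetric inequality, the volume in a light cube is at most $C\eta$ times the perimeter in that cube. So the light cubes together contain volume at most $C\eta$.

There are at most $C\eta^{-d}$ other cubes. Pass to a subsequence along which their number is constant and $u_n$, after recentring, converges in measure on each of them. This is possible by compactness in $BV$. The limits take stable values, and their total perimeter inside the cubes is at most $C_1$.

Move the faces of these cubes inwards by $t\in(0,1)$. Define $v_n$ to be the limit function on each reduced cube, and $q$ elsewhere. By Fubini's theorem, $t$ can be chosen so that the perimeter created on the new faces is at most $C\eta$.

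Inside the open reduced cubes, consider the closed balls $B(x,r)$ with $r\le1$ that have the following three properties for the limit function. It differs from a function flat at $x$ on measure at most $\eta^2r^d/2$. Its perimeter in the ball is at least $cr^{d-1}$. Its perimeter in $B(x,r)\setminus B(x,(1-2\eta)r)$ is at most $C\eta r^{d-1}$. By the structure theorem, all small balls around almost every point of the perimeter measure qualify. By the Vitali--Besicovitch theorem \cite[Theorem 2.19]{AFP}, finitely many disjoint such balls cover all but $\eta$ of the perimeter inside the reduced cubes. Properties (a)--(d) follow for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{barrier} in case (i)]
Write $u^\lambda=u(\cdot/\lambda)$. By Lemma \ref{pic}, $\|p^\lambda-q\|\le C\lambda^d$. Fix $\lambda_0\in(0,1)$ with $C\lambda_0^d\le r$. We have $\|p^\lambda-p^{\lambda'}\|\le R^C|\lambda-\lambda'|$. So we can let $\lambda$ decrease from $1$ to $\lambda_0$ in polynomially many steps, and then pass to $q$. By part 3 of Lemma \ref{pic}, it remains to prove
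\begin{equation}\label{goal}
\mu_V(\NN(p^\lambda,r))\ge e^{-\e A}\mu_V(E_p)\qquad\text{for }\lambda\in[\lambda_0,1].
\end{equation}

Suppose that \eqref{goal} fails along a sequence of data $(R,V,\L,p,\lambda)$ with $R\to\infty$. Let $\mathcal X$ be the set of skeletons of configurations in $E_p$. They have bounded perimeter after rescaling, and all are at distance $o(1)$ from $p$. Choose one of them for each term of the sequence and apply Lemma \ref{flat}. The parameter $\eta<\lambda_0$ will be chosen at the end, in terms of $\e$, $r$, $\lambda_0$ and $H$ only. We drop the index $n$. Below, $C$ does not depend on $\eta$ or $\lambda_0$, while the terms $o(\cdot)$ may. Let $y_i$ and $y_i'$ be lattice points nearest to $Rx_i$ and $\lambda Rx_i$. Put $\ell_i=\lambda r_iR$.

\smallskip
\emph{Step 1: a background configuration.} For $x_0\in[0,1)^d$, define $g(x)=v^\lambda((x+x_0)/R)$ on $\Z^d$. The set of points of a region where $v$ differs from its translate by a vector $a$ has measure at most $|a|$ times the perimeter of $v$ in the $|a|$-neighbourhood of the region. Average over $x_0$, and use (a), (d) and Markov's inequality. We find $x_0$ for which
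\begin{equation}\label{back}
\|g-v^\lambda\|=o(1),\qquad\Bigl|I(g)\setminus\bigcup_iB\bigl(y_i',(1-\tfrac32\eta)\ell_i\bigr)\Bigr|\le C\eta A .
\end{equation}
All values of $g$ are stable, so $D(g)=I(g)$.

\smallskip
\emph{Step 2: cutting and pasting.} Let $\xi\in\mathcal X$. Call $y_i'+x$, with $x\in B(0,\ell_i)$, a \emph{mismatch} if $\xi(y_i+x)\ne g(y_i'+x)$. A flat function is invariant under dilations about its centre. So (c) and \eqref{back} show that the $i$-th ball has at most $3\eta^2(r_iR)^d$ mismatches. By averaging we find integers $t_i\in[(1-\eta)\ell_i,(1-\eta/2)\ell_i]$ with two properties:
\begin{itemize}
\item at most $C\eta(r_iR)^{d-1}/\lambda_0$ mismatches lie within distance $3d\rho$ of the sphere of radius $t_i$ about $y_i'$;
\item only $o(A)$ defects of $\xi$ lie within distance $\sqrt R$ of the sphere of radius $t_i$ about $y_i$.
\end{itemize}
Let $Y$ and $Y'$ be the sets of lattice points in $\bigcup_iB(y_i,t_i)$ and $\bigcup_iB(y_i',t_i)$. In each union the balls are at mutual distance of order at least $R$. Define
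\[
\z(y_i'+x)=\xi(y_i+x)\ \text{ for }x\in B(0,t_i),\qquad\z=g\ \text{ off }Y'.
\]
By (b), and since $\L$ is a cube centred at $0$, we have $\z=q$ at distance greater than $CR/\eta$ from $\L$. So $\z\in\O^q(V)$ and $\dist(I(\z),V^c)\ge R$. By (a), \eqref{back} and the bound on mismatches,
\begin{equation}\label{near}
\|\z-p^\lambda\|\le C\eta .
\end{equation}

\smallskip
\emph{Step 3: the energy of $\z$.} Let $\Sigma$ consist of $I(g)\setminus Y'$ and of all sites within distance $\rho+1$ of both $Y'$ and its complement. Then $|\Sigma|\le CA$. A defect of $\z$ in $\Sigma$ lies within distance $\rho$ of a mismatch, or belongs to $I(g)$. Hence
\begin{equation}\label{kappa}
|D(\z)\cap\Sigma|\le\kappa A,\qquad\kappa=C\eta/\lambda_0 .
\end{equation}
All other defects of $\z$ lie in $Y'$ and are translates of defects of $\xi$. In particular $|D(\z)|\le CA$. All but $o(A)$ of these translates are at distance at least $\sqrt R$ from the spheres. Lemma \ref{eff} therefore gives
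\begin{equation}\label{energy}
\sum_xh_x(\z)\le\sum_{x\in Y}h_x(\xi)+C\kappa A+o(A).
\end{equation}

\smallskip
\emph{Step 4: summing over the discarded part.} There are at most $R^k$ choices for the radii $t_i$. Given the radii, $J=I(\xi)\cap\partial Y$ is a subset of size $o(A)$ of a set of size at most $CA$. So there are $e^{o(A)}$ choices for $J$. Fix the radii and $J$ so that the corresponding family $\mathcal X'\subset\mathcal X$ satisfies
\[
\sum_{\xi\in\mathcal X'}W(\xi)\ge e^{-o(A)}Z\,\mu_V(E_p),
\]
where $Z$ is the partition function of $\mu_V$. This also fixes $\Sigma$. Skeletons in $\mathcal X'$ that give the same $\z$ agree on $Y$. Sum over them using Lemma \ref{fill}, \eqref{energy} and \eqref{eq:eff}. The right side of \eqref{eq:eff} is at most $2$ for both $\xi$ and $\z$. For the set $\mathcal Z$ of configurations $\z$ obtained from $\mathcal X'$, this yields
\begin{equation}\label{sumW}
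\sum_{\z\in\mathcal Z}W(\z)\ge e^{-C\kappa A-o(A)}Z\,\mu_V(E_p).
\end{equation}

\smallskip
\emph{Step 5: multiplicities.} A configuration $\z$ need not be a skeleton, so different $\z$ may share a decoration $\s$. However, a contour of $\z$ that avoids $\Sigma$ is a translate of a contour of $\xi$, and so it is not small. The inserted contours are therefore the outermost ones among the small contours of $\s$ that avoid $I(\z)\cap\Sigma$. Thus $\s$ and the set $I(\z)\cap\Sigma$ determine $\z$. By \eqref{kappa}, for small $\kappa$ each $\s$ decorates at most $\exp(C\kappa\log(1/\kappa)A)$ elements of $\mathcal Z$.

By Lemmas \ref{dust} and \ref{pic} and by \eqref{near}, at least half of $W(\z)$ comes from decorations in $\NN(p^\lambda,C\eta+o(1))$. With \eqref{sumW} we obtain
\[
\mu_V\bigl(\NN(p^\lambda,C\eta+o(1))\bigr)\ge\exp\bigl(-C\kappa\log(1/\kappa)A-o(A)\bigr)\,\mu_V(E_p).
\]
For small $\eta$ this gives \eqref{goal} along the subsequence, a contradiction.
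\end{proof}

\subsection{Passage to infinite volume}

\begin{proof}[Proof of Theorem \ref{wpi}]
Fix $\e$, a large $R$ and a local function $F$. Write $\delta_y=\delta_y(F)$ and $L=R^d$. We work under $\mu=\mu^q_{V_\infty}$, where the cube $V_\infty$ is arbitrarily large and increases to $\Z^d$ at the end.

\smallskip
\emph{Step 1: reduction to local changes.} Let $\s,\s'$ be independent samples from $\mu$. For a disagreement cluster $X$, let $\s^X$ equal $\s'$ on $X$ and $\s$ elsewhere. Each $K_x$ meets at most one cluster. So exchanging the two samples on a cluster preserves $\mu\otimes\mu$. Exchanging them on all clusters changes the sign of $F(\s)-F(\s')$. The Efron--Stein inequality on each orbit of these exchanges gives
\begin{equation}\label{ES}
\Var_\mu(F)=\tfrac12\E\bigl(F(\s)-F(\s')\bigr)^2\le\tfrac12\E\sum_X\bigl(F(\s)-F(\s^X)\bigr)^2 .
\end{equation}

Disagreements lie in hulls of external contours of $\s$ or $\s'$. If the cluster $X_y$ of $y$ has diameter greater than $j$, there is a chain of distinct such hulls, starting at $y$, with gaps at most $2\rho$ and $\sum(\diam\gamma+2\rho)\ge j/2$. Summing over chains gives, for large $\tau$,
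\[
\P(\diam X_y>j)\le e^{-j}\sum_{i\ge1}\Bigl(2\sum_{\gamma:\,\dist(\hat\gamma,0)\le2\rho}w(\gamma)|\hat\gamma|e^{2\diam\gamma+4\rho}\Bigr)^i\le e^{-j}.
\]
Since $(F(\s)-F(\s^X))^2\le|X|\sum_{y\in X}\delta_y^2$, the clusters of diameter greater than $L$ contribute at most $e^{-A}\sum_y\delta_y^2$ to \eqref{ES}.

Put $\s^x=\s^X$ if $x$ is the lexicographically first site of a cluster $X$ with $\diam X\le L$. Otherwise put $\s^x=\s$. Then $\s^x$ has law $\mu$ and equals $\s$ at distance greater than $L$ from $x$. It remains to bound $\sum_x\E(F(\s)-F(\s^x))^2$. Only sites $x$ within distance $L$ of the support of $F$ contribute.

\smallskip
\emph{Step 2: a boundary far from large contours.} Fix such an $x$, and let $\L(t)$ be the cube of radius $t$ about it. Let $1\le j\le2A+1$, and put $\L^*=\L(10(2A+1)L)$. Condition on the external contours of $\s$ that do not fit in $\L(10jL)$, and on the spins in their hulls. Let $V_j$ be $\L(10jL)$ with these hulls removed. This is a domain. The conditioning fixes the spins off $V_j^\circ$, and those in $V_j^\circ$ have law $\mu_{V_j}$.

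Let $G_j$ be the event that $V_j\supset\L((10j-1)L)$ and that the configuration in $V_j$, extended by $q$, has skeleton $q$ off $\L((10j-3)L)$. Apply case (i) of Proposition \ref{local}, shifted by $x$. It gives a function $c_j$ of the conditioning with
\begin{equation}\label{Gj}
\mu\bigl((F-c_j)^21_{G_j}\bigr)\le e^{\e A}\sum_{y\in\L^*}\mu\bigl((F-E_yF)^2\bigr)+e^{-A}|\L^*|\sum_{y\in\L^*}\delta_y^2 .
\end{equation}

Let $T$ be the total size of the external contours that are not small and whose hulls meet $\L^*$. Domination by independent contours gives $\mu(e^T)\le2$. So $T\le A$ with probability at least $1-2e^{-A}$. The event $G_j$ can fail only if one of these hulls meets the shell $\L(10jL)\setminus\L((10j-3)L)$. If $T\le A$, there are at most $A$ such hulls, and each meets at most one shell. Hence, with probability at least $1-4e^{-A}$, there is $j$ such that both $\s$ and $\s^x$ lie in $G_j$.

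For this $j$, the two configurations differ only in $V_j^\circ$, so $c_j(\s)=c_j(\s^x)$. Consequently
\[
\E\bigl(F(\s)-F(\s^x)\bigr)^2\le4\sum_j\mu\bigl((F-c_j)^21_{G_j}\bigr)+4e^{-A}|\L^*|\sum_{y\in\L^*}\delta_y^2 .
\]
Insert \eqref{Gj} and sum over $x$. Each $y$ is counted at most $|\L^*|\le R^C$ times. Letting $V_\infty\uparrow\Z^d$, we get
\[
\Var_{\mu^q}(F)\le e^{2\e A}\EE(F)+e^{-A/2}\sum_y\delta_y^2
\]
for all $R\ge R_0$, where $R_0$ does not depend on $F$. Given $\delta$, take the least such $R$ with $e^{-A/2}\le\delta$. Then $A\le R_0^{d-1}+2^d\log(1/\delta)$. Since $\e$ is arbitrary, \eqref{eq:wpi} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
We use the standard passage from a weak Poincar\'e inequality to a decay rate \cite{RW}. By finite speed of propagation \cite[Chapter I]{Lig}, $\delta_y(P_uF)\le\min(\osc F,Ce^{Cu-|y|})$. Hence $\sum_y\delta_y(P_uF)^2\le Ct^d$ for $u\le t$ and $t\ge1$.

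Inequality \eqref{eq:wpi} extends to $P_uF$, by freezing the spins outside a growing cube and using dominated convergence. The function $\phi(u)=\Var_{\mu^q}(P_uF)$ has derivative $-2\EE(P_uF)$. So
\[
\phi\le-\tfrac12C_\e\delta^{-\e}\phi'+C\delta t^d\qquad\text{on }[0,t].
\]
It follows that $\phi(t)\le\phi(0)\exp(-2t\delta^\e/C_\e)+C\delta t^d$. Take $\delta=t^{-k-d}$ and $\e=1/(2k+2d)$.
\end{proof}

\section{Proof of the results on the hard-core gas}\label{hardcore}

We first complete Proposition \ref{local}. Droplets may now touch the boundary. Instead of dilating a droplet, we intersect it with a second droplet that slides away.

\begin{proof}[Proof of Lemma \ref{barrier} in case (ii)]
Reversing the order if necessary, assume $q=1$. Put $y_j=(js,0,\dots,0)$ for $0\le j\le R^2$. Choose a cube $V'$ with $\diam V'\le R^{4d}$ and $V\subset V'+y_j$ for all $j$.

The event $\mathcal D=\{\s\in\O^q(V'):p(\s)\le p\}$ is decreasing. By the FKG inequality, $\mu_{V'}(\mathcal D)\ge\mu_V(\mathcal D)\ge e^{-2A}$. By \eqref{reg} and Lemma \ref{pic}, there is a picture $\bar p\le p$ such that the set $\HH$ of regular configurations in $\mathcal D$ with picture $\bar p$ satisfies $\mu_{V'}(\HH)\ge e^{-o(A)}\mu_{V'}(\mathcal D)$. Let $\bar p_j$, $\HH_j$ and $\mathcal D_j$ be the translates by $y_j$, and put $p_j=p\vee\bar p_j$.

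Give each finite perturbation $\s$ of $q$ the weight $e^{-(H(\s)-H(q))}$, and write $[\,\cdot\,]$ for the total weight of a set. The Ahlswede--Daykin inequality \cite{AD} gives
\[
[E_p]\,[\HH_j]\le[E_p\vee\HH_j]\,[E_p\wedge\HH_j],
\]
where the sets on the right consist of all pairwise maxima and minima. We have $E_p\wedge\HH_j\subset\mathcal D_j$ and $E_p\vee\HH_j\subset\O^q(V)$. By shift invariance,
\[
\mu_V(E_p\vee\HH_j)\ge\mu_V(E_p)\frac{\mu_{V'}(\HH)}{\mu_{V'}(\mathcal D)}\ge e^{-o(A)}\mu_V(E_p).
\]
On a cell that is pure for two configurations, the picture of their maximum is the maximum of their pictures. Thus $E_p\vee\HH_j\subset\NN(p_j,o(1))$.

The picture $\bar p$ is at distance $o(1)$ from a skeleton with $O(A)$ broken bonds. Shifting that skeleton by $y_1$ changes $O(sA)=o(R^d)$ spins. So $\|p_j-p_{j+1}\|=o(1)$. Clearly $p_0=p$. Finally, $p$ and $\bar p$ each vanish on $O(R^{1/2})$ cells. Hence the zero sets of $p$ and $\bar p_j$ meet for only $O(R)$ values of $j$. So $p_l=q$ for some $l\le R^2$.
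\end{proof}

\begin{proof}[Proof of Theorem \ref{hc}]
\emph{Step 1: summing out the odd sites.} Identify the even sublattice with $\Z^d$ by choosing a basis. Let $k_y$ be the number of occupied neighbours of an odd site $y$. After summing over the odd spins, the even spins have, up to a constant, the Hamiltonian
\[
\sum_{y\text{ odd}}\Bigl[\Bigl(1-\frac{k_y}{2d}-1_{k_y=0}\Bigr)\log z-1_{k_y=0}\log(1+1/z)\Bigr].
\]
For large $z$ this has the form \eqref{ham} with $\beta=\log z$. Its ground states are the constants $0$ and $1$. It satisfies condition (ii) of Proposition \ref{local}, because $1_{k_y=0}$ is supermodular.

Let $q$ be a stable ground state, and let $\omega$ be the checkerboard equal to $q$ on even sites. It suffices to study the dynamics from $\omega$, since the other checkerboard $\omega'$ is a translate of it. Order the spins at each site so that $\omega$ is the maximal configuration. In this order the hard-core dynamics is monotone and the FKG inequality holds.

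For a domain $V$ of the even lattice, let $\tilde V$ consist of $V^\circ$ and its odd neighbours. Let $\pi_V$ be the hard-core measure on $\tilde V$ with boundary condition $\omega$, and let $\tilde\EE_V$ be its Dirichlet form. The even marginal of $\pi_V$ is $\mu_V$.

Let $\bar F$ be the conditional expectation of $F$ given the even spins. The odd spins are conditionally independent, so $\Var_{\pi_V}(F)\le\Var_{\mu_V}(\bar F)+\tilde\EE_V(F)$. For $x\in V^\circ$, let $F_x$ be the conditional expectation of $F$ given all spins other than those at $x$ and its neighbours. Then $\overline{F_x}$ does not depend on $\s_x$. Hence
\[
\EE_V(\bar F)\le\sum_x\pi_V\bigl((F-F_x)^2\bigr)\le C\tilde\EE_V(F).
\]
The last step holds because the dynamics on a block of $2d+1$ sites is irreducible under every boundary condition. For $\diam V\le R^{3d}$, Proposition \ref{local} now gives
\begin{equation}\label{hcwpi}
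\Var_{\pi_V}(F)\le Ce^{\e A}\tilde\EE_V(F)+e^{-A}(\osc F)^2 .
\end{equation}

\smallskip
\emph{Step 2: releasing the spins.} Build the cube of radius $R^d$ in the even lattice by adding sites in lexicographic order. This gives domains $\emptyset=V_0\subset\dots\subset V_l$. The measure $\pi_{V_{j-1}}$ is $\pi_{V_j}$ conditioned to equal $\omega$ at boundedly many sites. So its density with respect to $\pi_{V_j}$ is at most $C$. Apply \eqref{hcwpi} to the evolution of this density, as in the proof of Theorem \ref{decay}. After time $e^{2\e A}$, the dynamics in $\tilde V_j$ started from $\pi_{V_{j-1}}$ is within total variation distance $Ce^{-A/2}$ of $\pi_{V_j}$.

Run these $l$ stages in turn, starting from $\omega$. The final law is within $Cle^{-A/2}$ of $\pi_{V_l}$. Each spin is held at its maximal value until it is released. So under the monotone coupling this process lies above the unrestricted dynamics $X_t$ started from $\omega$. Also, the law of $X_t$ decreases in $t$. Centre the cube at a given site $x$, or next to it if $x$ is odd, and use (P2). For large $R$ we obtain
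\begin{equation}\label{onesite}
\P(X_t(x)=\omega_x)\le\pi^\omega(\s_x=\omega_x)+e^{-A/3}\qquad\text{for }t\ge e^{3\e A}.
\end{equation}
This holds on $\Z^d$, and on every even torus of side at least $CR^d$.

On $\Z^d$, couple $X_t$ above the stationary process with law $\pi^\omega$. By \eqref{onesite}, they differ at a given site with probability at most $e^{-A/3}$. Since $\e$ is arbitrary, part 1 follows.

\smallskip
\emph{Step 3: the two phases on the torus.} Let $G$ be the event that all components of $\{x:\s_x\ne\omega_x\}$ have diameter at most $n/10$. Define $G'$ in the same way with $\omega'$. We use the standard Peierls estimate
\begin{equation}\label{torus}
\pi_n(G\cup G')\ge1-e^{-cn}.
\end{equation}
Indeed, by the chessboard estimate \cite[Chapter 10]{FV}, the probability that none of $j$ given unit cubes carries a checkerboard pattern is at most $(C_dz^{-2^{-d}})^j$. So, with probability at least $1-e^{-cn}$, all connected sets of such cubes have diameter at most $n/20$. Outside their hulls the configuration is then a single checkerboard.

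A configuration in $G$ and one in $G'$ differ in at least two sites. Otherwise they would agree on a planar square of side $\lfloor n/4\rfloor$. This square would be partitioned into $\{\s\ne\omega\}$ and $\{\s\ne\omega'\}$, and one of these sets would cross it. In particular, $\pi_n$ is within $e^{-cn}$ of the equal mixture of $\pi_n(\cdot|G)$ and $\pi_n(\cdot|G')$.

Next we show that
\begin{equation}\label{lower}
\pi_n(\s_x=\omega_x\,|\,G)\ge\pi^\omega(\s_x=\omega_x).
\end{equation}
Reveal the spins at distance greater than $n/4$ from $x$. Then repeatedly reveal the neighbours of every revealed site at which $\s\ne\omega$. On $G$, the site $x$ stays hidden. The hidden spins have the hard-core law with boundary condition $\omega$, which dominates $\pi^\omega$. The event $G$ is increasing. So the FKG inequality for the hidden spins gives \eqref{lower}.

\smallskip
\emph{Step 4: conclusion.} Let $\e\in(0,1)$ and $k$ be as in part 2, and put $m=\lceil N^{1+\e}\rceil$. Let $X^m$ and $Y^m$ be the configurations after $m$ updates, started from $\omega$ and from $\pi_n(\cdot|G)$. Couple them monotonically.

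At every step, the law of the second chain is at most $\pi_n/\pi_n(G)$. To leave $G$, it must visit $(G\cup G')^c$. By \eqref{torus}, the law of $Y^m$ is therefore within $3me^{-cn}$ of $\pi_n(\cdot|G)$.

Take the least $R$ with $A\ge3(k+2)\log N$. Apply \eqref{onesite} with its parameter so small that it holds at $t=m/(2N)$. The law of $X^m$ decreases in $m$, and the number of updates up to time $t$ is Poisson with mean $m/2$. Hence
\[
\P(X^m(x)=\omega_x)\le\pi^\omega(\s_x=\omega_x)+N^{-k-2}+e^{-cm}.
\]
Together with \eqref{lower}, this gives
\[
\P(X^m\ne Y^m)\le\sum_x\bigl(\P(X^m(x)=\omega_x)-\P(Y^m(x)=\omega_x)\bigr)\le2N^{-k-1}.
\]
The same holds for $\omega'$ and $G'$. Averaging over the two checkerboards proves part 2 after exactly $m$ updates. Further updates do not increase the distance to $\pi_n$.
\end{proof}

\end{document}
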